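# The exact threshold of noisy nonadaptive group testing, and an explicit design that attains it

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotically optimal number of nonadaptive tests for exactly recovering $k=n^{\theta+o(1)}\to\infty$ random defectives among $n$ items. The result holds for every $\theta\in[0,1)$ and every finite memoryless channel acting on the test results. The lower bound is a strong converse for arbitrary test designs, and solves a problem left open by Chen and Scarlett and by Coja-Oghlan et al. The upper bound is attained by a deterministic Reed–Solomon design whose columns are computable in polylogarithmic time. No explicit design attaining the optimal constant was known, even without noise.

## 1. Introduction

### 1.1 The model and the theorem

There are $n$ items and a random set $S$ of defectives. Put $p=k/n$. Following Mazumdar [13], we consider two priors.

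- **Model 1.** Each item is defective independently with probability $p$.
- **Model 2.** $S$ is a uniformly random set of size $k$.

A *design* is a list of $m$ sets of items, called tests. Fix distinct distributions $P_0,P_1$ on a finite set $\Omega$, which we take to be the union of their supports. A test $\tau$ has input $X_\tau=\mathbf 1[\tau\cap S\neq\emptyset]$. Given $S$, the outcomes $Y_\tau\sim P_{X_\tau}$ are independent. The decoder must recover $S$ exactly from $Y=(Y_\tau)$. Noiseless testing is the case $P_0=\delta_0$, $P_1=\delta_1$.

A design is *strongly explicit* if the tests containing a given item can be listed deterministically in time $(\log n)^{O(1)}$.

Let $D$ denote relative entropy in nats. Put $Q_u=uP_0+(1-u)P_1$ and
$$I(u)=uD(P_0\|Q_u)+(1-u)D(P_1\|Q_u),\qquad \mathrm{Cap}=\max_u I(u).$$
For $s\in[0,1]$, put
$$\rho_s=\sum_{\omega:\,P_0(\omega)P_1(\omega)>0}P_1(\omega)^{1-s}P_0(\omega)^s,\qquad f(u,s)=-\ln(1-u+u\rho_s).$$
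By Hölder's inequality $\rho_s\le1$, with strict inequality for $0<s<1$. Define
$$c^*(\theta)=\inf_{u,s\in(0,1)}\max\left\{\frac{1-\theta}{I(u)},\ \frac{\theta+s(1-\theta)}{\ln(1/u)\,f(u,s)}\right\}.\tag{1}$$

**Theorem 1.** *Fix $P_0\ne P_1$ and $\theta\in[0,1)$. Let $k\to\infty$ with $\ln k/\ln n\to\theta$. The following hold in both models.*

**(a)** *If $c<c^*(\theta)$, then every design with at most $ck\ln n$ tests, with any decoder, recovers $S$ with probability $o(1)$.*

**(b)** *If $c>c^*(\theta)$, then there is a strongly explicit design with at most $ck\ln n$ tests, and a deterministic decoder, that recover $S$ with probability $1-o(1)$. The decoder uses $n(\log n)^{O(1)}$ arithmetic operations if $\theta>0$, and $(k\log n)^{O(1)}$ if $\theta=0$.*

Implied constants may depend on $c$, $\theta$ and the channel. We show below that $c^*(0)=1/\mathrm{Cap}$. Without noise,
$$c^*(\theta)=\max\left\{\frac{1-\theta}{\ln2},\ \frac{\theta}{\ln^22}\right\}.\tag{2}$$

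### 1.2 Previous results and what is new

**Explicit designs.** Mazumdar [13] obtained explicit designs with $O(k\log^2n/\log k)$ tests. Inan, Kairouz, Wootters and Özgür [10] showed that the Kautz–Singleton design [12] needs only $O(k\log n)$ tests when $k=\Omega(\log^2n)$, also under symmetric noise. They left smaller $k$ open.

The best previous noiseless constant is due to Tran and Scarlett [16]. They use $(1/\ln^22+\varepsilon)k\ln n$ tests, provided that $k=\Omega(\log^2 n)$ and $n$ is a power of a suitable field size. This restricts $\theta$ to $0,\frac12,\frac13,\dots$. Their constant is about $2.08$, whereas (2) is about $1.04$ at $\theta=\frac12$ and $0.96$ at $\theta=\frac13$.

Theorem 1(b) attains the optimal constant for every $\theta\in[0,1)$ and every channel, however slowly $k$ grows.

**The optimal number of tests.** Coja-Oghlan, Gebhard, Hahn-Klimroth and Loick [5] proved that (2) is the noiseless threshold, using a random design. Under symmetric noise, the capacity lower bound is known to be tight for small $\theta$ [14, 4].

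Chen and Scarlett [4] found the thresholds of two specific random designs under symmetric noise. For binary outcomes, Coja-Oghlan et al. [6] gave a random spatially coupled design with an efficient decoder, SPEX. They proved a matching lower bound for the random constant-column design. Both papers explicitly leave open a tight lower bound for *arbitrary* designs. The different regime $k=\Theta(n)$ is treated in [9], and [2] is a survey.

Theorem 1(a) is the missing lower bound. For binary outcomes, (1) equals the threshold of [6] (see Section 6), so SPEX is optimal among all nonadaptive schemes.

### 1.3 Ideas

Harris's inequality has been used in noiseless lower bounds to show that *all* tests of some item are masked by other defectives [1, 5]. Under noise, the dominant error involves partial masking together with misleading outcomes. Its probability must be estimated sharply however the tests overlap. We do this by decoupling batches of tests. We must also rule out any gain from mixing tests of different sizes, which follows from a concavity property (Lemma 3).

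The design is a sliding-window Kautz–Singleton design over a field of polylogarithmic size. Spatial coupling, and decoding by a sweep followed by a clean-up, come from [5, 6]. Here the randomness of $S$ replaces the randomness of the design (Lemma 7). The small field ensures that the sweep makes only $O(1)$ mistakes near any item, and the distance of the code stops these mistakes from spreading.

## 2. Preliminaries

"Whp" means with probability $1-o(1)$. We use two standard facts about Model 1 [3].

- **Harris's inequality.** The expectation of a product of nonnegative increasing functions of $S$ is at least the product of their expectations.
- **The Efron–Stein inequality.** For any function $H$,
$$\operatorname{Var}H(S)\le \mathbb E\sum_{y\in S}\big(H(S)-H(S\setminus\{y\})\big)^2.\tag{3}$$

The mutual information $I$ is continuous and concave on $[0,1]$, and $I(1)=0$.

**Lemma 2.** *For $0<u<1$,*
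$$\frac{I(u)}{\ln(1/u)}=\int_0^1u^{1-z}D(P_1\|Q_{u^z})\,dz.\tag{4}$$
*Moreover, $\limsup_{\theta\to0}c^*(\theta)\le c^*(0)=1/\mathrm{Cap}$.*

*Proof.* We have $I'(v)=D(P_0\|Q_v)-D(P_1\|Q_v)$, so $(I(v)/v)'=-D(P_1\|Q_v)/v^2$. Integrating from $u$ to $1$ and substituting $v=u^z$ gives (4).

By convexity, $D(P_1\|Q_v)\le vD(P_1\|P_0)$. So (4) gives $I(u)\le u\ln(1/u)D(P_1\|P_0)$. Also $f(u,s)\ge u(1-\rho_s)$, and $(1-\rho_s)/s\to D(P_1\|P_0)\in(0,\infty]$ as $s\to0$. Hence, at $\theta=0$, the maximum in (1) tends to $1/I(u)$ as $s\to0$. This gives $c^*(0)=1/\mathrm{Cap}$. Finally, $c^*$ is an infimum of continuous functions of $\theta$, so it is upper semicontinuous. ∎

For $\theta\in(0,1)$, put
$$b(s)=\theta+s(1-\theta),\qquad g(u)=\max_{s\in[0,1]}\frac{f(u,s)}{b(s)},\qquad G(u)=\ln(1/u)\,g(u).$$
Then
$$c^*(\theta)=\inf_{0<u<1}\max\{(1-\theta)/I(u),\ 1/G(u)\}.\tag{5}$$
Since $0\le G(u)\le\ln u\,\ln(1-u)/\theta$, the function $G$ extends continuously by $G(1)=0$.

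**Lemma 3.** *$G$ is concave on $(0,1]$.*

*Proof.* Let $F=f/b$. Subscripts on $f$ and $F$ denote partial derivatives.

If $\rho_s$ is constant, the maximizer of $F(u,\cdot)$ is $s(u)=0$. Otherwise $1-u+u\rho_s$ is a positive combination of at least two distinct exponentials in $s$, so $f_{ss}<0$. Then $F_{ss}=f_{ss}/b<0$ wherever $F_s=0$. In both cases the maximizer $s(u)$ is unique, hence continuous. Thus $g$ is $C^1$, with $g'=f_u/b$ evaluated at $s(u)$.

Each of the analytic functions $F_s(u,0)$ and $F_s(u,1)$ vanishes either identically or only at isolated points. Away from isolated points, therefore, $s(u)$ is locally either a fixed endpoint or a smooth interior critical point. It suffices to prove $G''\le0$ at such $u$.

There we have $bg''=f_{uu}+E$, where $E=0$ in the endpoint case. In the interior case, implicit differentiation and $b'/b=f_s/f$ give
$$E=\frac{(f_{us}-f_uf_s/f)^2}{-f_{ss}}.$$
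Write $\rho,\rho',\rho''$ for $\rho_s$ and its derivatives at $s(u)$. Put $w=e^f=1/(1-u+u\rho)>1$. Direct differentiation gives
$$f_u=\frac{w-1}{u},\qquad f_{uu}=f_u^2,\qquad f_s=-u\rho'w,\qquad f_{us}=-\rho'w^2.$$
In the interior case $\rho>0$ and $\rho'\neq0$. Cauchy–Schwarz gives $\rho\rho''\ge\rho'^2$, so
$$-f_{ss}=u\rho''w-(u\rho'w)^2\ge\rho'^2w^2u(1-u)/\rho.$$
Since $\sqrt w\le(w-1)/\ln w\le w$, in both cases
$$u(1-u)E\le\rho\Big(w-\frac{w-1}{\ln w}\Big)^2\le\rho w(\sqrt w-1)^2\le\rho w(w-1).$$
Now use $\ln(1/u)\le(1-u)/u$ and the identity $(1-u)(w-1)/u=1-\rho w$:
$$\begin{aligned}u^2bG''&=\ln w-2(w-1)+\ln(1/u)\big[(w-1)^2+u^2E\big]\\&\le\ln w-2(w-1)+(1-\rho w)(w-1)+\rho w(w-1)\\&=\ln w-(w-1)<0.\qquad∎\end{aligned}$$

**Lemma 4.** *Fix $\eta>0$, and let $V$ be a set of at most $(1-\eta)n$ items. For every $A\subseteq V$, the probability that $S\cap V=A$ in Model 2 is at most $O_\eta(1)$ times its probability in Model 1.*

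*Proof.* Model 2 is Model 1 conditioned on $|S|=k$. The ratio of the two probabilities is therefore
$$\frac{\Pr[\mathrm{Bin}(n-|V|,p)=k-|A|]}{\Pr[\mathrm{Bin}(n,p)=k]}.$$
By Stirling's formula, the numerator is $O((\eta k)^{-1/2})$ and the denominator is $\Theta(k^{-1/2})$. ∎

## 3. The lower bound

We prove a stronger statement for Model 1. In it, $k$ need not be an integer.

**Proposition 5.** *In Model 1, let $m\le ck\ln n$ with $c<c^*(\theta)$. Any possibly randomized decoder that outputs a list of at most $n$ sets includes $S$ with probability $o(1)$.*

**Proposition 5 implies Theorem 1(a).** Random designs reduce to deterministic ones by conditioning, so only Model 2 needs an argument.

Choose $\eta>0$ with $c/(1-\eta)<c^*(\theta)$, and a set $V$ of $\lfloor(1-\eta)n\rfloor$ items. Given a Model 2 decoder, we build a list decoder for the design restricted to $V$. For each $j=0,\dots,k$, it does the following.

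1. Draw a uniform $j$-set of items outside $V$.
2. In a copy of the outcomes, resample from $P_1$ those of the tests that meet this set.
3. Run the given decoder, and list the intersection of its output with $V$.

Let $\alpha(A)$ be the Model 2 success probability given $S\cap V=A$, with $\alpha(A)=0$ if $|A|>k$. When the defective set in $V$ is $A$, the trial $j=k-|A|$ lists $A$ with probability at least $\alpha(A)$. Proposition 5, applied to $V$, shows that $\alpha(S\cap V)$ has mean $o(1)$ in Model 1. By Lemma 4, it has mean $o(1)$ in Model 2.

We now prove Proposition 5. Put $\kappa=c/c^*(\theta)<1$, and let $\pi(\cdot\mid Y)$ be the posterior distribution of $S$. It suffices to show that
$$\pi(S\mid Y)\le n^{-2}\quad\text{whp}.\tag{6}$$
Indeed, the listed sets whose posterior is at most $n^{-2}$ have total posterior mass at most $1/n$. Unless stated otherwise, assume $\theta>0$.

### 3.1 Reduction to two cases

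First replace each test of size greater than $p^{-1}\ln^2n$ by an empty test. Whp all such tests had input $1$, so a decoder can simulate their outcomes.

There are now at most $cn\ln^3n$ item–test incidences. Delete the $o(n)$ items that lie in more than $\Delta=\ln^4n$ tests. A decoder can simulate these items too, by sampling their statuses and resampling the affected outcomes.

So it suffices to prove (6) for the reduced problem, which has $N=(1-o(1))n$ items.

Let $u_\tau=(1-p)^{|\tau|}$, and let $\bar u$ be the mean of these numbers. By (5), either $cI(\bar u)\le\kappa(1-\theta)$ or $cG(\bar u)\le\kappa$. Since $I$ and $G$ are concave, at least one of the following holds:
$$\text{(A)}\quad\sum_\tau I(u_\tau)\le\kappa(1-\theta)k\ln n,\qquad\qquad\text{(B)}\quad\sum_\tau G(u_\tau)\le\kappa k\ln n.$$

### 3.2 Case (A), and the case $\theta=0$

Let $Q=\bigotimes_\tau Q_{u_\tau}$ and
$$\iota=\sum_\tau\ln\frac{P_{X_\tau}(Y_\tau)}{Q_{u_\tau}(Y_\tau)},\qquad\text{so that}\quad\mathbb E\iota=\sum_\tau I(u_\tau).$$
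Empty tests contribute zero. Every other test has $u_\tau\ge e^{-2\ln^2n}$ and $1-u_\tau\ge p$, so each summand is $O(\ln^2n)$ in absolute value.

Thus $\operatorname{Var}(\iota\mid S)=O(m\ln^4n)$. By (3), $\operatorname{Var}\mathbb E[\iota\mid S]=O(k\Delta^2\ln^4n)$. Hence $\iota\le\mathbb E\iota+k$ whp.

Let $P_Y$ be the law of $Y$. Bayes' rule gives
$$\ln\pi(S\mid Y)\le|S|\ln p+\iota+\ln\frac{Q(Y)}{P_Y(Y)}.\tag{7}$$
By Markov's inequality, the last term is at most $\ln n$ whp. The first term is $-(1-\theta+o(1))k\ln n$ whp. So (A) implies (6).

For $\theta=0$, skip Section 3.1. In the definitions of $Q$ and $\iota$, replace every $u_\tau$ by a maximizer $u^*$ of $I$. Since $I'(u^*)=0$, both $D(P_0\|Q_{u^*})$ and $D(P_1\|Q_{u^*})$ equal $\mathrm{Cap}$. Given $S$, the variable $\iota$ then has mean $m\,\mathrm{Cap}\le\kappa k\ln n$ and variance $O(m)$. Again (7) gives (6).

### 3.3 Case (B): the expected ambiguity is large

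Call a test *private to $x$* if it contains $x$ and no defective other than $x$. Let $U_x$ be the number of such tests. It does not depend on the status of $x$. Put $R=(1-p)/p$. For $x\in S$, define
$$z_x=\min\Big\{1,\ R\prod_{\tau\text{ private to }x}\frac{P_0(Y_\tau)}{P_1(Y_\tau)}\Big\}.$$
Distinct defectives have disjoint sets of private tests. So, given $S$, the $z_x$ are independent, with means $h(U_x)$, where
$$h(a)=\sum_{\boldsymbol\omega\in\Omega^a}\min\{P_1^{\otimes a}(\boldsymbol\omega),\ RP_0^{\otimes a}(\boldsymbol\omega)\}\in[0,1].$$
Summing over the last coordinate shows that $h$ is nonincreasing.

We need the following form of the Shannon–Gallager–Berlekamp bound [15].

**Lemma 6.** *Let $\mu_0,\mu_1$ be products of $J$ finite distributions. Suppose that corresponding factors have intersecting supports, and that on the intersection their log-ratio has absolute value at most $K$. Then*
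$$\sum\min(\mu_1,R\mu_0)\ge\tfrac34e^{-2K\sqrt J}\min_{s\in[0,1]}\Phi(s),\qquad\Phi(s)=R^s\sum\mu_1^{1-s}\mu_0^s,$$
*where the sums run over the common support.*

*Proof.* Let $s$ minimize $\Phi$. Put $\zeta=\ln(R\mu_0/\mu_1)$, and let $\nu=\mu_1e^{s\zeta}/\Phi(s)$, a product distribution on the common support. The left side equals
$$\Phi(s)\,\mathbb E_\nu\min(e^{-s\zeta},e^{(1-s)\zeta}).$$
The mean $\mathbb E_\nu\zeta=\Phi'(s)/\Phi(s)$ is zero if $0<s<1$, nonnegative if $s=0$, and nonpositive if $s=1$. By Chebyshev's inequality, $|\zeta-\mathbb E_\nu\zeta|\le2K\sqrt J$ with probability at least $3/4$. On that event, in all three cases, the minimum is at least $e^{-2K\sqrt J}$. ∎

Fix $\kappa'\in(\kappa,1)$. Call a test *large* if $p|\tau|>\ln\ln n$. Call an item $x$ *regular* if:

1. every test containing $x$ has size at least $p^{-1/2}$;
2. $x$ lies in at most $(\ln n)^{1.2}$ tests that are not large;
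3. $\sum_{\text{large }\tau\ni x}u_\tau\le\sqrt{\ln n}$;
4. $\sum_{\tau\ni x}g(u_\tau)\le\kappa'\ln n$.

Condition 1 fails for at most $mp^{-1/2}=o(n)$ items. The quantities in conditions 2 and 3 have average $O(\ln\ln n)$ over the items. For condition 3, this holds because large tests satisfy $p|\tau|u_\tau\le\ln\ln n/\ln n$. So these two conditions also fail for only $o(n)$ items.

Since $p|\tau|\le\ln(1/u_\tau)$, the sum in condition 4 has average at most
$$\frac1{pN}\sum_\tau G(u_\tau)\le(\kappa+o(1))\ln n.$$
By Markov's inequality, $\Omega(n)$ items are regular.

**Claim.** *Uniformly over regular $x$, we have $\mathbb Eh(U_x)\ge n^{-\kappa'\theta-o(1)}$.*

*Proof.* A test $\tau\ni x$ is private to $x$ with probability $u'_\tau=(1-p)^{|\tau|-1}$. By Harris's inequality and condition 3, the probability that no large test is private to $x$ is at least $e^{-O(\sqrt{\ln n})}=n^{-o(1)}$.

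Split the remaining tests of $x$ into $J\le\lceil(\ln n)^{0.8}\rceil$ batches, each of size at most $\ell=\lceil(\ln n)^{0.4}\rceil$. Let $V_j$ count the tests in batch $j$ that are private to $x$.

The events $\{V_j\le a_j\}$ are increasing in $S$, as is the event that no large test is private. For every vector $(a_1,\dots,a_J)$, Harris's inequality and the monotonicity of $h$ give
$$\mathbb Eh(U_x)\ge n^{-o(1)}\,h\Big(\sum_ja_j\Big)\prod_j\Pr[V_j\le a_j].$$
Replace $\Pr[V_j\le a_j]$ by the smaller $\Pr[V_j=a_j]$, and average over the $(\ell+1)^J=n^{o(1)}$ vectors. We get
$$\mathbb Eh(U_x)\ge n^{-o(1)}\sum_{a_1,\dots,a_J}h\Big(\sum_ja_j\Big)\prod_j\Pr[V_j=a_j].\tag{8}$$
Thus the batches may be treated as independent, however the tests overlap.

The sum in (8) equals $\sum\min(\mu_1,R\mu_0)$, where the $j$th factor of $\mu_i$ draws $a$ from the law of $V_j$ and then draws $a$ independent samples from $P_i$. Corresponding factors have intersecting supports, because $\Pr[V_j=0]>0$ by condition 1. So Lemma 6 applies with $K=O(\ell)$, and $K\sqrt J=o(\ln n)$. With the convention $0^0=1$, it gives
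$$\mathbb Eh(U_x)\ge n^{-o(1)}\min_sR^s\prod_j\mathbb E\rho_s^{V_j}\ge n^{-o(1)}\min_sR^s\prod_{\tau\ni x}(1-u'_\tau+u'_\tau\rho_s).$$
The second step uses Harris's inequality and $\rho_s\le1$.

We have $u'_\tau\ge u_\tau$ and $1-u'_\tau\ge(1-1/|\tau|)(1-u_\tau)$. Replacing $u'_\tau$ by $u_\tau$ therefore costs at most a factor $(1-\sqrt p)^\Delta=1-o(1)$. Condition 4 gives $\sum_{\tau\ni x}f(u_\tau,s)\le\kappa'b(s)\ln n$ for every $s$. Hence
$$\mathbb Eh(U_x)\ge\min_s n^{s(1-\theta)-\kappa'b(s)-o(1)}\ge n^{-\kappa'\theta-o(1)}.\qquad∎$$

### 3.4 Case (B): concentration

Let $H(S)=\sum_{x\in S}h(U_x)$. By the claim, $\mathbb EH\ge n^{(1-\kappa')\theta-o(1)}$.

Call two defectives *partners* if they are the only two defectives in some test. Each defective has at most $\Delta$ partners. Deleting $y\in S$ removes its own term from $H$, can only decrease the terms of its partners, and leaves all other terms unchanged. So the differences $H_y=H(S)-H(S\setminus\{y\})$ satisfy
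$$0\le H_y\le\Delta+1,\qquad\sum_{y\in S}H_y\le(\Delta+1)H(S).$$
By (3), $\operatorname{Var}H\le(\Delta+1)^2\,\mathbb EH$. Given $S$, the sum $Z=\sum_{x\in S}z_x$ has mean $H$ and variance at most $H$. Two applications of Chebyshev's inequality give $Z\ge n^{\Omega(1)}$ whp.

By Chernoff's bound, whp every test contains at most $2\ln^2n$ defectives. Greedy colouring then splits $S$ into $O(\ln^6n)$ classes, in each of which no two items share a test. Some class $C$ has $\sum_{x\in C}z_x\ge n^{\Omega(1)}$.

Deleting a set $A\subseteq C$ from $S$ changes the inputs of exactly the tests private to members of $A$. Therefore
$$\pi(S\setminus A\mid Y)\ge\pi(S\mid Y)\prod_{x\in A}z_x.$$
Summing over $A\subseteq C$ gives
$$\pi(S\mid Y)\le\prod_{x\in C}(1+z_x)^{-1}\le2^{-\sum_{x\in C}z_x}\le2^{-n^{\Omega(1)}}.$$
This proves (6), and with it Proposition 5 and Theorem 1(a). ∎

## 4. The explicit design for $0<\theta<1$

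### 4.1 Construction

Choose $u,s\in(0,1)$ and $c_0<c$ such that $c_0$ exceeds both terms in (1). We may take $c_0$ and $d=\ln(1/u)$ rational. Put
$$L=\lceil c_0d\ln n\rceil,\qquad q=\text{the least prime}\ge L^3,\qquad B=\Big\lfloor\frac{dq}{pL}\Big\rfloor.$$

Number the items $0,\dots,n-1$. Item $x$ belongs to *group* $\lfloor x/B\rfloor$. If $x=\sum_jx_jq^j$ in base $q$, let $\varphi_x(T)=\sum_jx_jT^j\in\mathbb F_q[T]$.

Tests are indexed by pairs $(\nu,a)$, where $\nu$ is an integer called the *round* and $a\in\mathbb F_q$. **Item $x$ is placed in the $L$ tests**
$$\tau_i(x)=\big(\nu,\ \varphi_x(\nu\bmod q)\big),\qquad \nu=\lfloor x/B\rfloor+i-1,\qquad i=1,\dots,L.$$

The design is strongly explicit. It has at most $q(n/B+L)=(c_0+o(1))k\ln n$ tests.

Put $\Lambda=\ln(1/p)$. By the choice of $c_0$, there is a constant $\gamma>0$ such that, for large $n$,
$$L\,I(u)/d\ge\Lambda+5\gamma L,\qquad Lf(u,s)\ge\ln k+s\Lambda+2\gamma L.\tag{9}$$

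We work in Model 1 until the end of the section. We use three facts.

**(F1)** Two items share at most $r=\lfloor\log_qn\rfloor=o(L)$ tests.

Their polynomials are distinct and have degree at most $r$, and the rounds of an item are distinct modulo $q$.

**(F2)** An interval of $\ell$ items contains at most $\ell q^{-j}+2$ items lying in $j$ given tests.

If the tests have a common item, their rounds are distinct modulo $q$. By interpolation, the higher digits of a common item then determine its lowest $j$ digits.

**(F3)** Given a test and at most $j\le L$ groups, the probability that the test contains no defective from these groups is at least
$$(1-p)^{j(B/q+2)}\ge(1-o(1))u^{j/L}.$$
This follows from (F2).

### 4.2 Approximate independence

**Lemma 7.** *Fix constants $t,K$. Let $W$ be a set of at most $t$ items, and condition on their statuses. Let $\mathcal T$ be a set of tests, each meeting $W$. For $\tau\in\mathcal T$, let $\xi_\tau$ be a function of $(S\cap\tau,Y_\tau)$ with $|\xi_\tau|\le K$. Then, uniformly,*
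$$\mathbb E\prod_{\tau\in\mathcal T}e^{\xi_\tau}\le e^{o(L)}\prod_{\tau\in\mathcal T}\mathbb Ee^{\xi_\tau}.$$

*Proof.* For $y\notin W$, let $j(y)$ be the number of tests in $\mathcal T$ containing $y$. By (F1), $j(y)\le tr$. Let $M=\{y\notin W:j(y)\ge2\}$.

Each test lies within an interval of $LB$ items, and $pLB\le dq$. So (F2) gives
$$\delta:=\sum_{y\in M}pe^{2Kj(y)}\le\sum_{j=2}^{tr}\binom{tL}{j}e^{2Kj}\big(dq^{1-j}+2p\big)\le O(L^2/q)+pe^{o(L)}=o(1).$$
Here we used $r=o(L)$ and $p=e^{-\Omega(L)}$.

Let $F_\tau(S)=\mathbb E[e^{\xi_\tau}\mid S]\in[e^{-K},e^K]$. The left side of the lemma equals $\mathbb E\prod_\tau F_\tau(S)$. Moreover,
$$\prod_\tau F_\tau(S)\le\exp\Big(2K\sum_{y\in S\cap M}j(y)\Big)\prod_\tau F_\tau(S\setminus M).$$
The factors on the right depend on disjoint sets of unconditioned items, so they are independent. The first has mean at most $e^\delta$. Also,
$$\mathbb EF_\tau(S)\ge\Pr[S\cap M=\emptyset]\,\mathbb EF_\tau(S\setminus M)\ge(1-\delta)\,\mathbb EF_\tau(S\setminus M).$$
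The total loss is at most $e^\delta(1-\delta)^{-tL}=e^{o(L)}$. ∎

### 4.3 First pass

By (4) and Fatou's lemma, we can fix $\eta\in(0,1)$ such that
$$(1-\eta)\int_0^1u^{1-z}D(P_1\|Q_{(1-\eta)u^z})\,dz>I(u)/d-\gamma.\tag{10}$$
Put
$$v_i=(1-\eta)u^{i/L},\qquad\psi_i(\omega)=\ln\Big(\eta+(1-\eta)\frac{P_1(\omega)}{Q_{v_i}(\omega)}\Big).$$
Then $|\psi_i|\le K:=\ln(1/\eta)$, and
$$\mathbb E_{P_1}\psi_i\ge(1-\eta)D(P_1\|Q_{v_i})\ge0,\qquad\quad\mathbb E_{Q_v}e^{\psi_i}\le1\ \text{ for }v\ge v_i.\tag{11}$$
The first inequality follows from concavity of the logarithm. For the last, note that $\sum_\omega Q_vP_1/Q_{v_i}$ is affine in $v$, equals $1$ at $v=v_i$, and is at least $1$ at $v=0$ by Cauchy–Schwarz.

For a set $A$ of items, define the score
$$\sigma(x;A)=\sum_{i=1}^L\mathbf 1\big[\tau_i(x)\text{ contains no item of }A\text{ from a group before that of }x\big]\,\psi_i(Y_{\tau_i(x)}).$$

**First pass of the decoder.** Start with $S_1=\emptyset$. Process the items in increasing order, and add $x$ to $S_1$ if $\sigma(x;S_1)>\Lambda+2\gamma L$.

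Call $x$ *bad* if either

- $x\in S$ and $\sigma(x;S)\le\Lambda+3\gamma L$, or
- $x\notin S$ and $\sigma(x;S)\ge\Lambda+\gamma L$.

This definition uses the true set $S$, so it does not depend on the run of the decoder. A *window* is a run of at most $2L$ consecutive groups.

**Lemma 8.** *There is a constant $t$ such that each window contains $t$ or more bad items with probability at most $n^{-2}$.*

*Proof.* Fix a constant $t$ and a set $W$ of $t$ items, and condition on their statuses. Discard the tests shared by two members of $W$. By (F1), this changes each score by $o(L)$. Let $\chi_{x,i}$ denote the remaining summands of $\sigma(x;S)$, for $x\in W$.

The test $\tau_i(x)$ meets at most $L-i$ groups before that of $x$, and at most $i$ other groups.

Suppose $x\notin S$. Given that the indicator in $\chi_{x,i}$ equals $1$, the outcome has law $Q_v$ for some $v\ge v_i$, by (F3). So (11) gives $\mathbb Ee^{\chi_{x,i}}\le1$, and
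$$e^{-\Lambda-\gamma L}\prod_i\mathbb Ee^{\chi_{x,i}}\le pe^{-\gamma L}.\tag{12}$$

Suppose $x\in S$. By (F3) and (11),
$$\mathbb E\chi_{x,i}\ge(1-o(1))u^{1-i/L}(1-\eta)D(P_1\|Q_{v_i}).$$
By (9) and (10), these means sum to at least $\Lambda+4\gamma L$. Put $\beta=\min(1,\gamma/K^2)$. Hoeffding's lemma gives $\ln\mathbb Ee^{-\beta\chi_{x,i}}\le-\beta\,\mathbb E\chi_{x,i}+\beta^2K^2/2$. Therefore
$$e^{\beta(\Lambda+3\gamma L)}\prod_i\mathbb Ee^{-\beta\chi_{x,i}}\le e^{-\beta\gamma L/2}.\tag{13}$$

If every member of $W$ is bad, then
$$\sum_{x\in W\cap S}\beta\big(\Lambda+3\gamma L-\sigma(x;S)\big)+\sum_{x\in W\setminus S}\big(\sigma(x;S)-\Lambda-\gamma L\big)\ge0.$$
Apply Markov's inequality to the exponential of this sum, and use Lemma 7, (12) and (13). Then sum over the statuses of $W$, where each defective member contributes a prior factor $p$. This gives
$$\Pr[\text{every member of }W\text{ is bad}]\le e^{o(L)}\big(2pe^{-\beta\gamma L/2}\big)^t.$$
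A window has at most $2LB\le2dq/p$ items, and $q=e^{o(L)}$. The union bound over $W$ is thus $e^{-t\beta\gamma L/2+o(L)}$. This is at most $n^{-2}$ for a large enough constant $t$. ∎

So whp every window has fewer than $t$ bad items. On this event, **the first pass errs only on bad items.** We prove this by induction on $x$.

All items sharing a test with $x$ lie in one window. By the induction hypothesis, fewer than $t$ of them have been misclassified so far. By (F1),
$$|\sigma(x;S_1)-\sigma(x;S)|\le trK<\gamma L.$$
Hence $x$ is classified correctly unless it is bad.

### 4.4 Second pass

Let $\lambda(\omega)$ be $\ln(P_1(\omega)/P_0(\omega))$ clipped to $[-K',K']$. As $K'\to\infty$, both $\mathbb E_{P_1}e^{-s\lambda}$ and $\mathbb E_{P_0}e^{(1-s)\lambda}$ tend to $\rho_s$. Fix $K'$ so that both are at most some $\bar\rho<1$ satisfying
$$-\ln(1-u+u\bar\rho)\ge f(u,s)-\gamma.$$
Define
$$\sigma'(x;A)=\sum_{\tau\ni x}\mathbf 1[\tau\cap A\subseteq\{x\}]\,\lambda(Y_\tau).$$

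**Second pass of the decoder.** Output $\{x:\sigma'(x;S_1)>\Lambda\}$.

On the event above, $|\sigma'(x;S_1)-\sigma'(x;S)|\le trK'=o(L)$ for every $x$. An error at $x$ therefore requires one of the following:

- $x\in S$ and $\sigma'(x;S)\le\Lambda+trK'$;
- $x\notin S$ and $\sigma'(x;S)\ge\Lambda-trK'$.

By (F3), each indicator in $\sigma'(x;S)$ equals $1$ with probability at least $u-o(1)$. When it does, the outcome has law $P_1$ if $x\in S$, and $P_0$ otherwise.

Apply Markov's inequality with exponents $-s$ and $1-s$ respectively, and Lemma 7 with $W=\{x\}$. Since $pe^{s\Lambda}=e^{-(1-s)\Lambda}$, each of the two events has probability at most
$$p\,e^{s\Lambda+o(L)}(1-u+u\bar\rho)^L\le n^{-1}e^{-\gamma L+o(L)},$$
by (9). A union bound over $x$ proves exact recovery whp in Model 1.

Each event in this union bound, and each event in Lemma 8, depends only on the test noise and on the statuses of at most $4LB=o(n)$ items. By Lemma 4, the same bounds hold in Model 2 up to a constant factor.

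With one counter per test, both passes take $n(\log n)^{O(1)}$ operations. This proves Theorem 1(b) for $\theta>0$. ∎

## 5. The explicit design for $\theta=0$

We use the design of Section 4 as the inner code in a concatenation in the style of Forney [7]. A related use of tagged, coded pieces of an item's name appears in [8].

We need one standard fact [7, 11]. For each $\varepsilon>0$ there is $\delta>0$ such that, for all large $J$, some binary linear code of dimension $J$ and length at most $(1+\varepsilon)J$ corrects $\delta J$ errors. Its construction, encoding and decoding take deterministic polynomial time. We may assume that no coordinate of the code is identically zero.

Let $c>1/\mathrm{Cap}$. By Lemma 2, we can choose an integer $A\ge2$, a number $c_1>c^*(1/(A+3))$ and $\varepsilon>0$ with
$$(1+3\varepsilon)(1+3/A)\,c_1<c.$$
Put $a=\lceil\log_2k\rceil$ and $n_0=2^{(A+3)a}$. Since $k\to\infty$, Section 4 gives an *inner design* for $k$ defectives among $n_0$ symbols. It has at most $c_1k\ln n_0$ tests and error probability $o(1)$.

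**Construction.** Read the binary expansion of an item $x$ from its least significant end. Its first $3a$ bits are its *tag*. The remaining bits, padded with zeros, form pieces $x_1,\dots,x_J$ of $Aa$ bits each, where
$$J=\lceil(\log_2n-3a)/(Aa)\rceil\to\infty.$$
Apply the outer code of dimension $J-2$ to $(x_1,\dots,x_{J-2})$, separately in each bit position. Append $\lceil\varepsilon J\rceil$ copies of each of $x_1\oplus x_{J-1}$ and $x_1\oplus x_J$.

This produces words $w_1(x),\dots,w_{J'}(x)$ of $Aa$ bits, with $J'\le(1+3\varepsilon)J+2$. All pieces can be recovered efficiently if $o(J)$ of the words are wrong or missing.

Take $J'$ copies of the inner design. In copy $j$, place $x$ in the tests of the symbol $(\mathrm{tag}(x),w_j(x))$. This design is strongly explicit. Its number of tests is at most $J'c_1k\ln n_0\le ck\ln n$ for large $n$.

**Analysis.** For uniform $x$, the tag and the first $J-2$ pieces are jointly within total variation distance $2^{-Aa}=o(1/k)$ of uniform. Hence, for each $j$, the symbol $(\mathrm{tag}(x),w_j(x))$ is within $o(1/k)$ of uniform. For the appended words, this holds because, outside an event of probability at most $2^{-Aa}$, the tag and $x_1$ are uniform even given $x_{J-1}$ and $x_J$.

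Whp $|S|\le2k$. Given any such size, $S$ is within distance $o(1)$ of a sample of independent uniform items, since $k^2=o(n)$. Consequently:

- the defectives have distinct tags whp, since $k^2=o(2^{3a})$;
- in each copy, their symbols are within distance $o(1)$ of a uniform set of size $|S|$.

In Model 1, both $\mathrm{Bin}(n,k/n)$ and $\mathrm{Bin}(n_0,k/n_0)$ are within distance $o(1)$ of $\mathrm{Poisson}(k)$. So in either model each copy is decoded incorrectly with probability $o(1)$, uniformly in $j$. By Markov's inequality, whp only $o(J)$ copies fail. No independence between the copies is needed.

The decoder keeps the tags that appear in more than half of the decoded copies. For each such tag, it collects the accompanying word from every copy where that word is unique, and decodes the pieces. Whp this returns exactly $S$. It takes $n_0(\log n)^{O(1)}=(k\log n)^{O(1)}$ operations. This completes the proof of Theorem 1. ∎

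## 6. Concluding remarks

**The SPEX threshold is optimal.** For binary outcomes and $0<\theta<1$, the paper [6] attains $c_{\rm ex}(\theta)\,k\ln(n/k)$ tests asymptotically. So Theorem 1(a) gives $c^*\le(1-\theta)c_{\rm ex}$.

For the reverse inequality, let $c$ exceed both terms of (1) at $(u,s)$, and put $d=\ln(1/u)$. Let $\mu_i$ be the distribution on $\Omega\cup\{*\}$ that equals $uP_i$ on $\Omega$. For every distribution $\nu$, Jensen's inequality gives
$$(1-s)D(\nu\|\mu_1)+sD(\nu\|\mu_0)\ge f(u,s)>\frac{(1-s)\theta+s}{cd}.$$
Thus $cd\,D(\nu\|\mu_1)\le\theta$ forces $cd\,D(\nu\|\mu_0)>1$. Take $\nu$ with mass $y$ on $\Omega$ and conditional law $\mathrm{Bernoulli}(z)$. This shows that $c/(1-\theta)$ satisfies the conditions defining $c_{\rm ex,0}$ and $c_{\rm ex,1}$ in [6, Section 1.3]. The remaining term there is $c_{\rm ex,2}=1/I(u)$. Hence $c^*=(1-\theta)c_{\rm ex}$.

**What remains open.** Theorem 1 does not cover bounded $k$, $k=n^{1-o(1)}$, or zero-error recovery. Our decoders run in time polynomial in the number of tests, but the exponent depends on $\theta$ or on the gap $c-c^*$. We do not know whether the threshold can be attained with decoding time nearly linear in the number of tests.

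## References

1. M. Aldridge. Individual testing is optimal for nonadaptive group testing in the linear regime. *IEEE Trans. Inf. Theory*, 2019.
2. M. Aldridge, O. Johnson, J. Scarlett. *Group Testing: An Information Theory Perspective*, 2nd ed. arXiv:1902.06002.
3. S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.
4. J. Chen, J. Scarlett. Exact thresholds for noisy non-adaptive group testing. arXiv:2401.04884.
5. A. Coja-Oghlan, O. Gebhard, M. Hahn-Klimroth, P. Loick. Optimal group testing. *Combin. Probab. Comput.*, 2021.
6. A. Coja-Oghlan, M. Hahn-Klimroth, L. Hintze, D. Kaaser, L. Krieg, M. Rolvien, O. Scheftelowitsch. Noisy group testing via spatial coupling. arXiv:2402.02895.
7. G. D. Forney. *Concatenated Codes*. MIT Press, 1966.
8. V. Guruswami, H.-P. Wang. Noise-resilient group testing with order-optimal tests and fast-and-reliable decoding. Preprint, 2023.
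9. L. Hintze, L. Krieg, O. Scheftelowitsch, H. Zhu. Noisy group testing in the linear regime: exact thresholds and efficient algorithms. *COLT*, 2025.
10. H. A. Inan, P. Kairouz, M. Wootters, A. Özgür. On the optimality of the Kautz–Singleton construction in probabilistic group testing. arXiv:1808.01457.
11. J. Justesen. A class of constructive asymptotically good algebraic codes. *IEEE Trans. Inf. Theory*, 1972.
12. W. Kautz, R. Singleton. Nonrandom binary superimposed codes. *IEEE Trans. Inf. Theory*, 1964.
13. A. Mazumdar. Nonadaptive group testing with random set of defectives. arXiv:1503.03597.
14. J. Scarlett, V. Cevher. Phase transitions in group testing. *SODA*, 2016.
15. C. E. Shannon, R. G. Gallager, E. R. Berlekamp. Lower bounds to error probability for coding on discrete memoryless channels I. *Information and Control*, 1967.
16. T.-K. Tran, J. Scarlett. Improved constants in the Kautz–Singleton construction for probabilistic group testing. arXiv:2611.25468.
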